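\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}\def\P{\mathbb P}
\def\C{\mathcal C}\def\H{\mathcal H}\def\G{\mathcal G}\def\F{\mathcal F}
\def\En{\mathcal E}\def\N{\mathcal N}\def\S{\mathcal S}\def\V{\mathcal V}
\def\Ent{\mathsf H}\def\g{\mathfrak g}\def\n{\mathbf n}\def\dd{\mathsf d}
\def\eps{\varepsilon}\def\Law{\operatorname{Law}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Sharp phase transition and long time behavior for the dynamic $P(\Phi)_2$ equation}
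\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Consider the dynamic $P(\Phi)_2$ equation
\[
\partial_t\Phi=(\Delta-1)\Phi-\wick{P'(\Phi)}+\sqrt2\,\xi\quad\text{on }\R^2 .
\]
We prove that the phase transition of the continuum $\Phi^4_2$ and $\Phi^4_3$ theories is sharp: the spontaneous magnetization is positive as soon as the mass parameter $r$ is below the point $r_c$ where the susceptibility diverges. We also prove that, for every $P$, the law of every solution approaches the set of Gibbs measures as $t\to\infty$, and that the dynamics is ergodic exactly when the magnetization has no jump. Hence the $\Phi^4_2$ dynamics is ergodic for $r>r_c$ and in every nonzero field, and is not ergodic for $r<r_c$ in zero field.

\medskip\noindent\emph{Key words}: Stochastic quantization, Sharp phase transition, Gibbs measures, Ergodicity
\end{abstract}

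\section{Introduction}
Stochastic quantization describes a Euclidean field theory as the long time limit of a Langevin dynamics. For the $P(\Phi)_2$ theory this dynamics is
\begin{equation}\label{eq:spde}
\partial_t\Phi=(\Delta-1)\Phi-\wick{P'(\Phi)}+\sqrt2\,\xi,
\end{equation}
where $\xi$ is space-time white noise and $P$ is a polynomial of even degree $n\ge4$ with positive leading coefficient. On a torus the description is fully justified. Da Prato and Debussche \cite{DD} solved the equation, and Tsatsoulis and Weber \cite{TW} proved exponential ergodicity for quartic $P$. The support theorems of Matsuda \cite{Mat} and of Hairer and Sch\"onbauer \cite{HSch} extend this to every $P$.

On the plane, where the quartic equation was solved by Mourrat and Weber \cite{MW}, the theory has phase transitions. This raises two questions: where does ergodicity break down, and what do solutions do when it does?

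For the first question take
\begin{equation}\label{eq:quartic}
P(\phi)=\tfrac\lambda4\phi^4+\tfrac{r-1}2\phi^2-h\phi ,
\end{equation}
and let $r_c$ be the infimum of those $r$ for which the susceptibility at $h=0$ is bounded in the volume. For $r>r_c$, Bauerschmidt and Dagallier \cite{BD} proved a uniform log-Sobolev inequality, and Bauerschmidt, Dagallier and Weber \cite{BDW} deduced ergodicity on the plane. Ergodicity in three dimensions is proved in \cite{DHYZ} at high temperature and in \cite{Erg3} up to the critical temperature. On the other side, symmetry breaking is known for very negative $r$ \cite{GJS,FSS}. These results leave room for an intermediate phase with infinite susceptibility and no magnetization. On a fixed lattice such a phase was excluded by Aizenman, Barsky and Fern\'andez \cite{ABF}. The continuum problem is stated as open in \cite[Section 1]{BDW}.

Our first result settles this problem in dimensions two and three. The spontaneous magnetization satisfies
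\[
m^*(r)\ge\sqrt{2(r_c-r)/(3\lambda)}\qquad\text{for every }r<r_c .
\]
See Theorem \ref{thm:sharp}. We apply the Ising inequality of \cite{ABF} to the block spins of Simon and Griffiths \cite{SG}, and observe that only the couplings inside a block survive in the limit. This gives a differential inequality in $r$ and $h$ that involves neither the lattice spacing nor the counterterms.

For the second question, the classical results concern lattice systems. Holley and Stroock \cite{HS} and Fritz \cite{Fr} showed that stationary measures in two dimensions are Gibbs. Convergence to the set of Gibbs measures is known for translation invariant initial laws; see \cite{JK} and the references there. Our second result is that, for every $P$ and every solution of \eqref{eq:spde} on $\R^2$,
\[
\operatorname{dist}\big(\Law(\Phi(t)),\{\text{Gibbs measures}\}\big)\to0\qquad(t\to\infty).
\]
See Theorem \ref{thm:long}. There is no time average, and no assumption on the temperature or on the symmetry or growth of the initial law.

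The proof compares the solution at time $t$ with a solution on a torus of side $O(t)$, whose relative entropy turns out to be $o(t^2)$. By the sharp angle of analyticity of symmetric semigroups, this is just enough for the law to vary slowly in time. A continuum version of the argument of \cite{HS} then identifies the time averages.

\subsection{Outline}
Section \ref{sec:pre} collects definitions and known results. Section \ref{sec:sharp} proves sharpness. Section \ref{sec:long}, which is independent of it apart from Corollary \ref{cor:phase}, treats the long time behavior. Appendix \ref{sec:app} contains estimates of solutions used in Section \ref{sec:long}.

\subsection{Notations}
\begin{enumerate}[(i)]
\item $\T_L^d=(\R/L\Z)^d$ for integers $L\ge20$, and $\T_L=\T_L^2$. We write $B(x,R)$ for an open ball and $B_R=B(0,R)$.
\item $A=1-\Delta$. The Sobolev space $\H^1$ has norm $\ip{u,Au}^{1/2}$.
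\item $\C^s=B^s_{\infty,\infty}$ and $|f|_{s,x}=\|f\|_{\C^s(B(x,3))}$. We fix $\alpha=1/(10n)$.
\item $\phi(\psi)$ is the pairing with a test function, so $\phi(1)$ is the integral of $\phi$. The gradient $\nabla F$ of a functional is taken in $L^2$.
\item $\Ent(\cdot|\cdot)$ is relative entropy. Laws of fields on $\R^2$ are compared in a fixed complete metric for weak convergence on $\H^{-1}_{\rm loc}$.
\item The constants in $C$ and $\lesssim$ may depend on $P$. They do not depend on $L$ or on the solution unless this is indicated.
\end{enumerate}

\section{Preliminaries}\label{sec:pre}
\subsection{Random currents}
Consider an Ising model on a finite set $\V$ with couplings $J_{uv}\ge0$ and field $k>0$. Add a vertex $\g$ with $\sigma_\g=1$ and $J_{u\g}=k$. A current $\n$ assigns a nonnegative integer to each pair of vertices. Its weight is $w(\n)=\prod J_{uv}^{\n_{uv}}/\n_{uv}!$, and $\partial\n$ is the set of vertices of odd degree. We write $uv=\{u\}\triangle\{v\}$.

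For $S\subset\V\cup\{\g\}$, let $\ip\cdot_S$ be the model which keeps only the couplings inside $S$. Let $Z^U_S$ be the total weight of currents in $S$ with $\partial\n=U$. Then $\ip{\sigma_U}_S=Z_S^U/Z_S^\emptyset$ for even $U$. We omit $S$ when it is the whole set. Connections always refer to $\n_1+\n_2$.

\begin{proposition}[Switching lemma]\label{prop:switch}
Let $\n_1$ range over all currents and $\n_2$ over currents in $S$. For $u,v\in S$ and every bounded function $F$ of $\n_1+\n_2$,
\[
\sum_{\partial\n_1=U,\ \partial\n_2=uv}w(\n_1)w(\n_2)F
=\sum_{\partial\n_1=U\triangle uv,\ \partial\n_2=\emptyset}w(\n_1)w(\n_2)F\,1_{\{u\leftrightarrow v\text{ in }S\}}.
\]
\end{proposition}
\begin{proof}See \cite[Lemma 2.2]{ADS}.\end{proof}

\subsection{The $\Phi^4_d$ measures}
Let $d\in\{2,3\}$, $\lambda>0$ and $\eps=2^{-i}$. The lattice measure on $(\eps\Z/L\Z)^d$ has density proportional to
\begin{equation}\label{eq:lattice}
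\exp\Big(-\eps^d\sum_x\big[\tfrac12\phi_x(-\Delta^\eps\phi)_x+\tfrac\lambda4\phi_x^4+\tfrac{r+a_\eps}2\phi_x^2-h\phi_x\big]\Big).
\end{equation}
Here $a_\eps=-3\lambda G_\eps(0)+1_{\{d=3\}}6\lambda^2\|G_\eps\|_{L^3}^3$, where $G_\eps$ is the Green function of $1-\Delta^\eps$ on $\eps\Z^d$. Set $M^\eps_L(r,h)=\E\phi_0$ and $\chi_L^\eps(r)=\partial_hM_L^\eps(r,0)$.

\begin{proposition}\label{prop:lattice}\leavevmode
\begin{enumerate}[(i)]
\item For $h\ge0$, $M_L^\eps$ is nonincreasing in $r$ and concave in $h$. Also $\chi_L^\eps$ is nonincreasing in $r$.
\item As $\eps\to0$, $M_L^\eps$ and $\chi_L^\eps$ converge to the magnetization $M_L(r,h)$ and the susceptibility $\chi_L(r)$ of the $\Phi^4_d$ measure on $\T^d_L$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) consists of the Griffiths and GHS inequalities \cite{SG}. At $h=0$ the lattice measures converge weakly; see \cite{GRS,GRS2} for $d=2$, and \cite{HM} together with \cite{GH,HSch} for $d=3$. By \cite{New}, $X=\phi(1)$ satisfies $\E X^4\le3(\E X^2)^2$ and $\E e^{hX}\le e^{h^2\E X^2/2}$. The first bound, tightness and the Paley--Zygmund inequality show that $\E X^2$ stays bounded. The second then gives convergence of all exponential moments, hence (ii).
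\end{proof}

We define
\[
r_c=\inf\{r:\sup_L\chi_L(r)<\infty\},\qquad m^*(r)=\lim_{h\downarrow0}\limsup_{L\to\infty}M_L(r,h).
\]
It is known that $r_c$ is finite \cite{GJS,FSS,BD}.

\subsection{The dynamic $P(\Phi)_2$ equation}
Let $\gamma$ and $\gamma_L$ be the centered Gaussian measures with covariance $A^{-1}$ on $\R^2$ and on $\T_L$. For a polynomial $Q$, let $\wick{Q(\phi)}_\eps$ be $Q$ applied to a mollification of $\phi$ and Wick ordered with the variance under $\gamma$. We use the same constants on $\T_L$. The limit as $\eps\to0$ is $\wick{Q(\phi)}$, and
\begin{equation}\label{eq:binom}
\wick{Q(\phi+u)}=\sum_j\tfrac1{j!}\wick{Q^{(j)}(\phi)}\,u^j\qquad(u\in\H^1_{\rm loc}).
\end{equation}
Let $Z$ be the stationary solution of $(\partial_t+A)Z=\sqrt2\xi$. Its Wick polynomials have all moments in $C_t\C^{-\alpha}$ on unit space-time cubes, uniformly in $L$. Their approximations converge there at a rate $\eps^c$ \cite{MW,TW}.

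\begin{definition}
A \emph{solution} on $\R^2$ or $\T_L$ is a process $\Phi=Z+v$ on a filtered probability space carrying the white noise $\xi$, where $v\in C((0,\infty);C^1_{\rm loc})$ is adapted and $(\partial_t+A)v=-\wick{P'(Z+v)}$. The dynamics on $\R^2$ is \emph{ergodic} if there is a law $\nu$ such that $\Law(\Phi(t))\to\nu$ for every solution.
\end{definition}
No condition is imposed at $t=0$ or at spatial infinity. The solutions of \cite{MW,BDW} are included.

\begin{definition}[{\cite[Section VII]{GRS}}]
Let $\F_\Lambda$ be the $\sigma$-field generated by the field in $\Lambda$, and let $V_\Lambda=\wick{P(\phi)}(1_\Lambda)$. A law $\nu$ is a \emph{Gibbs measure} if, for every open disc $\Lambda$, its restriction to $\F_\Lambda$ equals $\Psi e^{-V_\Lambda}\gamma$ with $\Psi$ measurable for $\F_{\partial\Lambda}$.
\end{definition}

On $\T_L$ put $V=\wick{P(\phi)}(1)$, so that $\nabla V=\wick{P'(\phi)}$. We have $e^{-V}\in L^p(\gamma_L)$ for all finite $p$, and we set $\mu_L=e^{-V}\gamma_L/\mathcal Z$.

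\begin{proposition}\label{prop:torus}\leavevmode
\begin{enumerate}[(i)]
\item The equation on $\T_L$ is globally well posed and defines a $\mu_L$-symmetric Markov process. Its semigroup $e^{t\mathcal L}$ on $L^2(\mu_L)$ is associated with the closure of $\En(F,F)=\int\|\nabla F\|_{L^2}^2d\mu_L$ from smooth cylinder functions.
\item For $1<p\le2$, $\|\mathcal Le^{t\mathcal L}\|_{L^p(\mu_L)\to L^p(\mu_L)}\le1/(t\sqrt{p-1})$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (i) see \cite{DD,TW} and \cite[Section 3]{RZZ}. By \cite{LP}, a symmetric Markov semigroup is analytic and contractive on $L^p$ in the sector of half-angle $\arcsin(2\sqrt{p-1}/p)$. Cauchy's estimate gives (ii).
\end{proof}

\section{Sharpness of the phase transition}\label{sec:sharp}
\begin{theorem}\label{thm:sharp}
Let $d\in\{2,3\}$ and $\lambda>0$. For all $L$, $r_0\in\R$ and $m>0$,
\begin{equation}\label{eq:finite}
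M_L\big(r_0-\tfrac32\lambda m^2,\,h\big)\ge m\qquad\text{whenever }h\chi_L(r_0)>m .
\end{equation}
Consequently $m^*(r)=0$ for $r>r_c$, and $m^*(r)\ge\sqrt{2(r_c-r)/(3\lambda)}$ for $r<r_c$.
\end{theorem}

\subsection{Technical lemmas}
The first lemma is a form of the inequality of \cite{ABF}. We need it on a graph which is not a box of $\Z^d$, so we give a proof, using ideas of Duminil-Copin and Tassion \cite{DT}. A semicolon denotes covariance.

\begin{lemma}\label{lem:ising}
Suppose $\ip{\sigma_v}=m$ for all $v\in\V$. Then, for $o\in\V$,
\[
m\le k\sum_{u\in\V}\ip{\sigma_o;\sigma_u}+m^3+m^2\sum_{\{u,v\}\subset\V}J_{uv}\ip{\sigma_o;\sigma_u\sigma_v}.
\]
\end{lemma}
\begin{proof}
Let $\mathbf Z^{U,U'}[\cdot]$ be the sum of $w(\n_1)w(\n_2)/(Z^\emptyset)^2$ over the pairs in a given event with $\partial\n_1=U$ and $\partial\n_2=U'$. Then $\mathbf P=\mathbf Z^{\emptyset,\emptyset}$ is a probability measure. Let $\S$ be the set of vertices not connected to $\g$. Switching gives $\mathbf P(o\in\S)=1-m^2$.

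On $\{\S=S\}$ both currents vanish on the edges leaving $S$ and are unconstrained inside $S$. Hence $\mathbf Z^{ou,\emptyset}[\S=S]=\ip{\sigma_o\sigma_u}_S\mathbf P(\S=S)$ for $o,u\in S$. By switching,
\begin{equation}\label{eq:i1}
\ip{\sigma_o;\sigma_u}=\mathbf Z^{ou,\emptyset}[o\not\leftrightarrow\g]=\mathbf E\big[\ip{\sigma_o\sigma_u}_\S1_{\{o,u\in\S\}}\big].
\end{equation}
In the same way,
\[
\ip{\sigma_o;\sigma_u\sigma_v}=\mathbf Z^{o\g\triangle uv,\emptyset}[o\not\leftrightarrow\g]=\delta_{uv}+\delta_{vu},\qquad
\delta_{uv}=\mathbf Z^{ou\triangle v\g,\emptyset}[o\leftrightarrow u,\ o\not\leftrightarrow\g].
\]
In $\delta_{uv}$, fix the cluster $K$ of $o$. It contains neither $v$ nor $\g$. Giving $\n_2$ the sources $v\g$ multiplies the sum by $\ip{\sigma_v}_{K^c}$, which is at most $m$ by Griffiths' inequality. Switching once more,
\begin{equation}\label{eq:i2}
m\delta_{uv}\ge\mathbf Z^{ou,\emptyset}[o\not\leftrightarrow\g,\ v\leftrightarrow\g]
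=\mathbf E\big[\ip{\sigma_o\sigma_u}_\S1_{\{o,u\in\S,\ v\notin\S\}}\big].
\end{equation}

Now fix $S\subset\V$ with $o\in S$, and expand $Z^{o\g}Z_S^\emptyset$. The current $\n_1$ contains a path from $o$ to $\g$. Let $(u,v)$ be its first edge leaving $S$, so that $o\leftrightarrow u$ in $S$. The weight of $\n_1$ is at most $J_{uv}$ times the weight of $\n_1$ with one unit removed from this edge. Proposition \ref{prop:switch} then gives $Z^{o\g}Z_S^\emptyset\le\sum_{u\in S,v\notin S}J_{uv}Z^{v\g}Z_S^{ou}$, that is,
\[
m\le\sum_{u\in S}\ip{\sigma_o\sigma_u}_S\Big(k+m\sum_{v\in\V\setminus S}J_{uv}\Big).
\]
Take $S=\S$, integrate over $\{o\in\S\}$, and use \eqref{eq:i1} and \eqref{eq:i2}.
\end{proof}

\begin{lemma}\label{lem:pde}
For all $\eps$, $L$, $r$ and $h>0$, the function $M=M_L^\eps$ satisfies
\begin{equation}\label{eq:pde}
M\le h\,\partial_hM-3\lambda M^2\,\partial_rM .
\end{equation}
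\end{lemma}
\begin{proof}
Write the exponent in \eqref{eq:lattice} as
\[
\Sigma(\phi)-\sum_x\big(\tfrac g4\phi_x^4+\tfrac b2\phi_x^2-k\phi_x\big),\qquad\Sigma(\phi)=\eps^{d-2}\sum_{x\sim y}\phi_x\phi_y ,
\]
with $g=\lambda\eps^d$, $k=h\eps^d$ and $b=\eps^d(r+a_\eps)+2d\eps^{d-2}$. Put $N$ Ising spins at each site $x$, and let $S_x$ be their sum. Set $\phi_x=S_x/(cN^{3/4})$ with $c^4=3g$. Consider the Ising model with weight
\[
\exp\Big(\sum_x\Big[\frac{S_x^2}{2N}-\frac b2\phi_x^2+k\phi_x\Big]+\Sigma(\phi)\Big).
\]
It is transitive, and it is ferromagnetic for large $N$. Under the weight $e^{S_x^2/2N}$ alone, the law of $\phi_x$ converges to the law with density proportional to $e^{-c^4\phi^4/12}=e^{-g\phi^4/4}$. Hence all moments of $\phi$ converge to those of \eqref{eq:lattice} \cite{SG}.

Let $M_N=\ip{\phi_0}$. The mean of a single spin is $cN^{-1/4}M_N$, and $S_x^2/N=c^2N^{1/2}\phi_x^2$. Lemma \ref{lem:ising}, divided by $cN^{-1/4}$, reads
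\[
M_N\le k\sum_x\ip{\phi_0;\phi_x}+\frac{c^2M_N^3}{\sqrt N}
+\frac{c^2M_N^2}{\sqrt N}\Big\langle\phi_0;\frac{c^2\sqrt N-b}2\sum_x\phi_x^2+\Sigma(\phi)\Big\rangle .
\]
As $N\to\infty$, the cubic term and the terms containing $b$ and $\Sigma$ disappear. We obtain $M\le k\partial_kM-3gM^2\partial_bM$. Finally $k\partial_k=h\partial_h$ and $g\partial_b=\lambda\partial_r$.
\end{proof}

\subsection{Proof of sharpness}
\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Fix $\eps$ and $L$, and let $u(r,h)=h/M_L^\eps(r,h)$. This function is smooth for $h\ge0$, with $u(r,0)=1/\chi_L^\eps(r)$ and $\partial_ru\ge0$. Dividing \eqref{eq:pde} by $M^2$ gives
\[
\partial_hu\le3\lambda h\,u^{-2}\,\partial_ru .
\]
Let $u_0>1/\chi_L^\eps(r_0)$ and $y(h)=u(r_0-\frac32\lambda h^2/u_0^2,\,h)$. Then $y(0)<u_0$ and
\[
y'\le3\lambda h\,(y^{-2}-u_0^{-2})\,\partial_ru .
\]
Thus $y'\le0$ wherever $y\ge u_0$, and so $y\le u_0$ for all $h$. At $h=mu_0$ this is \eqref{eq:finite} for the lattice measure. Proposition \ref{prop:lattice}(ii) transfers it to the continuum.

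Let $r<r_0<r_c$ and define $m>0$ by $r=r_0-\frac32\lambda m^2$. Since $\chi_L(r_0)$ is unbounded, for each $h>0$ there are infinitely many $L$ with $h\chi_L(r_0)>m$. Hence $m^*(r)\ge m$, and we let $r_0\uparrow r_c$. For $r>r_c$, concavity gives $M_L(r,h)\le h\sup_L\chi_L(r)$, so $m^*(r)=0$.
\end{proof}

\section{Long time behavior on the plane}\label{sec:long}
We return to $d=2$ and general $P$. Let $\mathsf M_L(h)$ be the mean of $L^{-2}\phi(1)$ under the torus measure for the polynomial $P(\phi)-h\phi$. The jump of the magnetization is
\[
\mathsf j(P)=\lim_{h\downarrow0}\limsup_{L\to\infty}\big(\mathsf M_L(h)-\mathsf M_L(-h)\big).
\]

\begin{theorem}\label{thm:long}\leavevmode
\begin{enumerate}[(i)]
\item As $t\to\infty$, the distance from $\Law(\Phi(t))$ to the set of Gibbs measures tends to zero, uniformly over all solutions $\Phi$ on $\R^2$.
\item The dynamics is ergodic if and only if $\mathsf j(P)=0$. If $\mathsf j(P)>0$, there are two stationary solutions whose means differ by $\mathsf j(P)$.
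\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:phase}
Let $P$ be given by \eqref{eq:quartic}. The dynamics is ergodic if $h\ne0$ or $r>r_c$. If $h=0$ and $r<r_c$, it has stationary solutions with means $\pm m^*(r)\ne0$.
\end{corollary}
\begin{proof}
For $h=0$ we have $\mathsf j(P)=2m^*(r)$, and Theorem \ref{thm:sharp} applies. For $0<h'<h$, concavity gives
\[
M_L(r,h+h')-M_L(r,h-h')\le2h'M_L(r,h-h')/(h-h').
\]
Since $M_L$ is bounded in $L$ by Lemma \ref{lem:moments}, $\mathsf j(P)=0$. The case $h<0$ is symmetric.
\end{proof}

\subsection{Technical lemmas}
In this subsection $\rho_t$ is the law at time $t$ of a solution on $\T_L$, and we write $\mu=\mu_L$, $\gamma=\gamma_L$. Lemma \ref{lem:moments} applies to $\rho_t$ for $t\ge1$. It also applies to $\mu$, which is the law of a stationary solution.

\begin{lemma}\label{lem:density}
$L^{-2}\Ent(\rho_t|\mu)\to0$ as $\min\{t,L\}\to\infty$ with $L$ a power of two, uniformly over solutions.
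\end{lemma}
\begin{proof}
Since $\Ent(\mu|\gamma)\ge0$, we have $\log\mathcal Z\le-\E_\mu V\lesssim L^2$. By Lemma \ref{lem:moments},
\[
\Ent(\rho_1|\mu)=\Ent(\rho_1|\gamma)+\E_{\rho_1}V+\log\mathcal Z\lesssim L^2 .
\]
The entropy of $\rho_\tau=f_\tau\mu$ decreases at rate at least $4\En(\sqrt{f_\tau},\sqrt{f_\tau})$. So at some time in $[1,t]$ the law $\rho=f\mu$ satisfies
\[
I:=\E_\rho\|s\|_{L^2}^2\lesssim L^2/(t-1),\qquad s=\nabla\log f .
\]
It suffices to bound $\Ent(\rho|\mu)$.

\emph{STEP 1: blocks.} Tile $\T_L$ by open squares $B$ of dyadic side $b$. Let $E_B$ consist of the products of polynomials of degree at most $N$ with a fixed smooth bump, which is positive exactly on $B$. Let $\pi$ be the $\H^1$-orthogonal projection onto $\bigoplus E_B$. Write $\phi=x+y$ with $x=\pi\phi=\sum x_B$. Under $\gamma$, the $x_B$ and $y$ are independent.

For $u\in\C^{3/2}$ let $u^\circ$ solve $Au^\circ=0$ in each block, with the boundary values of $u$. The spaces $E_B$ become dense in $\H_0^1(B)$ as $N\to\infty$. By compactness we can fix $N=N(b)$ so that
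\[
\|(1-\pi)u-u^\circ\|_{\H^1(B)}\le b^{-2}\max_{z\in\bar B\cap\Z^2}|u|_{3/2,z}.
\]
As $u^\circ$ minimizes the energy, $\|u^\circ\|_{\H^1(B)}^2\lesssim\sum_{z\in\partial B\cap\Z^2}|u|_{3/2,z}^2$. Suppose $u$ is random and all moments of $|u|_{3/2,z}$ are bounded uniformly in $z$. Then
\begin{equation}\label{eq:proj}
\E\|(1-\pi)u\|_{\H^1}^2\lesssim L^2/b .
\end{equation}
By the maximum principle and Sobolev embedding, all moments of $\|(1-\pi)u\|_{L^{2n}(B(z,3))}$ are also bounded uniformly in $z$ and $b$. Moreover $(1-\pi)Z$ is a conditional expectation of $Z$. Hence, under $\rho$ and under $\mu$, the local $B^{-\alpha}_{2n,\infty}$ norms of $y$ have moments bounded uniformly in $b$.

\emph{STEP 2: the law of $y$.} Put $\vartheta=I/L^2+1/b$. Apply \eqref{eq:proj} to $u=A^{-1}\nabla V$. The Gaussian log-Sobolev inequality gives
\[
\Ent(\rho^y|\gamma^y)\le\tfrac12\E_\rho\|(1-\pi)A^{-1}(s-\nabla V)\|_{\H^1}^2\lesssim\vartheta L^2 ,
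\]
and the same bound holds for $\mu^y$. By Talagrand's inequality we can couple $y\sim\rho^y$ and $y'\sim\mu^y$ so that $u=y-y'$ satisfies $\E\|u\|_{\H^1}^2\lesssim\vartheta L^2$. Given $(y,y')$, sample $\phi'$ from $\mu(\cdot|y')$.

Let $V^\flat(y)=-\log\int e^{-V(y+x)}\gamma(dx)$. Since $\Ent(\mu^y|\gamma^y)\ge0$, we have $\log\mathcal Z\le-\E V^\flat(y')$. By Jensen's inequality,
\[
\Ent(\rho^y|\mu^y)-\Ent(\rho^y|\gamma^y)\le\E[V^\flat(y)-V^\flat(y')]\le\E[V(\phi'+u)-V(\phi')].
\]
Expand the last term by \eqref{eq:binom} and a partition of unity at unit scale. For $1\le j\le n$, the product rule and interpolation give, with local norms,
\[
\|u^j\|_{B^\alpha_{1,1}}\lesssim\|u\|_{B^{2\alpha}_{j,\infty}}^j\lesssim\|u\|_{\H^1}\|u\|_{B^{-\alpha}_{2n,\infty}}^{j-1}.
\]
By the Cauchy--Schwarz inequality and STEP 1, $\Ent(\rho^y|\mu^y)\lesssim(\vartheta+\sqrt\vartheta)L^2$.

\emph{STEP 3: the law of $x$ given $y$.} The measure $\mu(\cdot|y)$ is a product of measures $\mu_B\propto e^{-U_B}\gamma_B$, where $U_B(x)=V(y+x)-V(y)$ for $x\in E_B$. So the conditional entropy is at most $\sum_B\E\,\Ent(\rho_B|\mu_B)$, where $\rho_B$ is the law of $x_B$ given all the other variables. Let $I_B$ be the Fisher information of $\rho_B$ relative to $\mu_B$. The $E_B$ are orthogonal in $L^2$, so $\sum_B\E I_B\le I$.

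Let $\Lambda_B$ be the largest absolute value of a coefficient of the polynomial $U_B$ in a fixed basis. By \eqref{eq:binom}, all moments of $\Lambda_B$ and $x_B$ are bounded in terms of $b$. The leading part of $U_B$ is a positive multiple of $\int x^n$, whose Hessian is positive definite at every $x\in E_B\setminus\{0\}$. On $\{\Lambda_B\le M\}$, the measure $\mu_B$ is therefore a bounded perturbation of a uniformly log-concave one, and $\Ent(\rho_B|\mu_B)\le C_{b,M}I_B$. In every case, the log-Sobolev inequality for $\gamma_B$ and the bound $U_B\ge-C_b(1+\Lambda_B)^n$ give
\[
\Ent(\rho_B|\mu_B)\le C_bI_B+C_b\,\E_{\rho_B}(1+\Lambda_B+|x_B|)^{2n}.
\]
We use this on $\{\Lambda_B>M\}$. Altogether,
\[
L^{-2}\Ent(\rho|\mu)\lesssim\vartheta+\sqrt\vartheta+C_{b,M}I/L^2+C_b/M .
\]
Choose $b$, then $M$, then $t$ large.
\end{proof}

\begin{lemma}\label{lem:slow}
Fix $K\ge1$ and $\tau>0$. Then $\|\rho_{t+\tau}-\rho_t\|_{\rm TV}\to0$ as $t\to\infty$, uniformly over solutions and over powers of two $L\in[t,Kt]$.
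\end{lemma}
\begin{proof}
Let $\eta>0$ and $\rho_{t/2}=f\mu$. By Lemma \ref{lem:density}, $\int f\log_+f\,d\mu\le\eta t^2$ for large $t$. Put $M=\sqrt\eta\,t^2$, $p=1+1/M$ and $f_1=f1_{\{f\le e^M\}}$. Then $\|f-f_1\|_{L^1}\le\sqrt\eta$ and $\|f_1\|_{L^p}\le e$. By Proposition \ref{prop:torus}(ii),
\[
\|e^{(t/2+\tau)\mathcal L}f-e^{t\mathcal L/2}f\|_{L^1}\le2\sqrt\eta+2e\tau\sqrt M/t=2\sqrt\eta+2e\tau\eta^{1/4}.\qedhere
\]
\end{proof}

The next lemma shows that time averages almost satisfy the integration by parts formula of a Gibbs measure. Set $\beta_\psi=\phi(A\psi)+\wick{P'(\phi)}(\psi)$.

\begin{lemma}\label{lem:average}
Let $t,R_0\ge1$ and $\bar\rho=\kappa\int_0^\infty e^{-\kappa\tau}\rho_{t+\tau}\,d\tau$ with $0<\kappa\le(2R_0)^{-8}$. Let $\psi\in C_c^\infty(B_{R_0})$, and let $F_0$ be a smooth bounded cylinder function of the field in $B_{R_0}$. Then
\[
\big|\E_{\bar\rho}[\partial_\psi F_0-F_0\beta_\psi]\big|\lesssim\|F_0\|_\infty\|\psi\|_{L^2}\big/\sqrt{\log(1/\kappa)} .
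\]
\end{lemma}
\begin{proof}
The argument of \cite{HS} restricts the law to a box, which is too singular here. We instead observe the field through white noise, with a precision that blows up at the boundary of a disc.

\emph{STEP 1: observations.} Let $W$ be an independent white noise on $\T_L\times\R_+$. For $R\ge1$ and $\delta\in(0,1]$ set $\dd(x)=\operatorname{dist}(x,B_R)$ and
\[
q=\sinh^{-2}\tfrac{\dd+\delta}2,\qquad\ell=(1+q)^{-1/2}=\tanh\tfrac{\dd+\delta}2,\qquad\omega=q\ell^2\le\min\{1,4e^{-\dd}\}.
\]
Let $\G=\G_{R,\delta}$ be generated by the variables $\phi(\int\zeta(\cdot,a)\,da)+W(\zeta)$, where $\zeta$ is a test function on $\{(x,a):0<a<q(x)\}$. As $\delta\downarrow0$ these $\sigma$-fields increase to a $\sigma$-field $\G_R$. It is increasing in $R$ and determines $\phi$ on $B_R$.

Write $\E_0$ for expectation when $\phi\sim\gamma$. Given $\G$, the field is then Gaussian with covariance $\Gamma=(A+q)^{-1}$, and its mean $\bar\phi$ is $\Gamma q\phi$ plus a function of $W$. Thus, differentiating in $\phi$,
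\begin{equation}\label{eq:commute}
\nabla\E_0[X|\G]=T\,\E_0[\nabla X|\G],\qquad T=q\Gamma=1-A\Gamma .
\end{equation}

For $\phi=Z+v\sim\rho_t$, the observations are those of $Z+\chi_{R+1}v$, with $W$ shifted by $(1-\chi_{R+1})v1_{\{a<q\}}$. Here $\chi_{R+1}$ is the cutoff of Lemma \ref{lem:moments}. The squared $L^2$ norm of the shift has mean $O(R)$. By Lemma \ref{lem:moments}(ii),
\begin{equation}\label{eq:obs}
\text{the law of the observations has entropy $O(R^2)$ relative to $\P_0$.}
\end{equation}

\emph{STEP 2: regularization.} Write $\rho_t=f\mu$ and $\bar\rho=\bar f\mu$, so that $\bar f=\kappa(\kappa-\mathcal L)^{-1}f$. Truncate $f$ at a high level, normalize it, and mix it with a small multiple of $1$. These choices may depend on $L$. They preserve \eqref{eq:obs} and the second moment bounds on $|\wick{P(\phi)}|_{-\alpha,x}$ and $|\nabla V|_{-\alpha,x}$ for both measures, up to fixed factors. They change the left side of the lemma arbitrarily little. So we may assume that $f$ and $\bar f$ are bounded above and away from zero.

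Let $f_j\to\bar f$ in $D(\En)$ be smooth cylinder densities, uniformly bounded above and away from zero. For large $j$, the measure $f_j\mu$ satisfies the same moment bounds. From now on $\E$ refers to $\phi\sim f_j\mu$, and $s=\nabla\log f_j$. The resolvent equation gives, for $F\in D(\En)$,
\begin{equation}\label{eq:resolvent}
\E\ip{s,\nabla F}\le\kappa(\E_{f\mu}F-\E F)+o_j(1)\|F\|_{D(\En)}.
\end{equation}

Let $g=f_je^{-V}/\mathcal Z$ and $\theta=\min\{1,\operatorname{dist}(\cdot,B_R^c)/\delta\}$. We take
\[
F=\E_W[\log G+U],\qquad G=\E_0[g|\G],\qquad U=\E_0[\wick{P(\phi)}(\theta)\,|\,\G],
\]
where $\E_W$ averages over $W$. By \eqref{eq:commute},
\[
\nabla F=\E_W[T(\bar s-\mathsf e)],\qquad\bar s=\E[s|\G],\qquad\mathsf e=\E[\nabla V|\G]-\theta\,\E_0[\nabla V|\G].
\]
To see that $F\in D(\En)$, first replace $\log G$ by $\log(G+\eps)$. Since $T$ maps $\H^{-1}$ into $L^2$, this function and its $L^2$-gradient are in $L^4(\gamma)$. It is therefore a limit of cylinder functions in that norm, and so in $D(\En)$. Then let $\eps\to0$ by dominated convergence.

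We have $\E\log G\ge0$. Also $\E_{f\mu}\log G\lesssim R^2$ by \eqref{eq:obs}, since $\E_0G=1$. As $\delta\to0$, $U\to V_{B_R}$ in $L^2(\P_0)$, and the mean of $V_{B_R}$ is $O(R^2)$ under both measures. Hence \eqref{eq:resolvent} becomes
\begin{equation}\label{eq:balance}
\E\ip{\bar s,T\bar s}\le\E\ip{\bar s,T\mathsf e}+C\kappa R^2+o_\delta(1)+o_j(1)\|F\|_{D(\En)}.
\end{equation}

\emph{STEP 3: estimates of $T$.} Put $\tn w^2=\int q(|\nabla w|^2+w^2/\ell^2)$. Since $|\nabla q|\le q/\ell$,
\[
\ip{(A+q)w,qw}\ge\tfrac12\tn w^2,\qquad|\ip{(A+q)w,qw'}|\le2\tn w\,\tn{w'}.
\]
In particular
\begin{equation}\label{eq:coercive}
2\ip{u,Tu}\ge\tn{\Gamma u}^2\ge\int(Tu)^2/\omega ,
\end{equation}
and $T$ has norm at most $2$ on $L^2$. For a distribution $u$ define
\[
\N_x(u)=\sup\big\{u(\zeta):\zeta\in\H_0^1(B(x,\ell(x))),\ \|\nabla\zeta\|_{L^2}\le\ell(x)^{-2}\big\}.
\]
Interpolation between $L^1$ and $W^{1,1}$ gives $\N_x(u)\lesssim\ell(x)^{-\alpha}|u|_{-\alpha,x}$.

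On $B(x,\ell(x))$, both $q$ and $\ell$ are comparable to their values at $x$. Choose functions $\chi_x$ supported in this ball, with $\int\chi_x\,dx=1$ and $|\chi_x|+\ell|\nabla\chi_x|\lesssim\ell^{-2}$. Then $|u(\chi_xqw)|$ is bounded by a constant times $\N_x(u)q(x)^{1/2}\tn w_{B(x,\ell(x))}$. Integrate in $x$ with $w=\Gamma u$ and apply the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{eq:energy}
\tn{\Gamma u}^2\lesssim\int\omega(x)\,\N_x(u)^2\,dx .
\end{equation}

\emph{STEP 4: the error $\mathsf e$.} We split the integral \eqref{eq:energy} for $u=\mathsf e$ into three regions.

If $\dd(x)\ge\delta$, then $\theta=0$ on $B(x,\ell(x))$, so $\E\N_x(\mathsf e)^2\lesssim\ell(x)^{-2\alpha}$. This region contributes $O(\min\{R,L\})$.

The points within $2\delta$ of $\partial B_R$ have area $O_L(\delta)$. There $\E\N_x(\mathsf e)^2\lesssim_{L,j}\delta^{-2\alpha}$ by H\"older's inequality, as $g\in L^2(\gamma)$. This contribution tends to zero with $\delta$.

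At the remaining points, $\theta=1$ on $B(x,\ell(x))$ and $\ell\asymp\delta$. For $\zeta$ as in the definition of $\N_x$, $\mathsf e(\zeta)$ is $G^{-1}$ times the conditional $\P_0$-covariance of $g$ and $\nabla V(\zeta)$. The Gaussian covariance identity gives
\[
\mathsf e(\zeta)=\E[\Theta(\zeta w)|\G],\qquad w=\Gamma(s-\nabla V),\qquad\Theta=\int_0^1\wick{P''(\phi_\tau)}\,d\tau .
\]
Here $\phi_\tau=\bar\phi+\tau(\phi-\bar\phi)+\sqrt{1-\tau^2}\,\phi''$, with $\phi''$ an independent centered Gaussian field of covariance $\Gamma$. Each $\phi_\tau$ has law $\gamma$ under $\P_0$, so $\|\Theta\|_{\C^{-\alpha}}$ has all moments, uniformly in $\delta$. We have $\|\zeta w\|_{L^1}\lesssim\delta\tn w$ and $\|\nabla(\zeta w)\|_{L^1}\lesssim\tn w$, hence $\|\zeta w\|_{B^\alpha_{1,1}}\lesssim\delta^{1-\alpha}\tn w$. By \eqref{eq:energy}, $\tn w\lesssim_L\delta^{-\alpha}\|s-\nabla V\|_{\C^{-\alpha}}$. Therefore $\E\N_x(\mathsf e)^2\lesssim_{L,j}\delta^{2-4\alpha}$.

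We conclude that
\begin{equation}\label{eq:error}
\limsup_{\delta\to0}\E\tn{\Gamma\mathsf e}^2\lesssim\min\{R,L\},
\end{equation}
and that $\mathsf e(\zeta)\to0$ in $L^2(\P)$ for each $\zeta\in C_c^\infty(B_R)$.

In particular $\limsup_\delta\|\nabla F\|_{L^2(\mu)}$ is bounded uniformly in $j$ and $R$. The same holds for $\|F\|_{L^2(\mu)}$, because up to a bounded term $\log G$ lies between $-\E_0[V|\G]$ and $\E_0[e^{-V}|\G]$. So for large $j$ the last term of \eqref{eq:balance} is at most $\kappa$ in the limit $\delta\to0$, for all $R$.

\emph{STEP 5: conclusion.} Let $s_R=\E[s|\G_R]$ and
\[
I(R)=\E\int_{B_R}s_R^2,\qquad I_{\rm out}(R)=\E\int_{B_R^c}e^{-\dd}s_R^2 .
\]
As $\delta\to0$, $\bar s\to s_R$ in $L^2$. Both $T\bar s$ and $T\mathsf e$ are bounded in $L^2$. Hence $\Gamma\bar s=T\bar s/q$ and $\Gamma\mathsf e=T\mathsf e/q$ tend to zero on $B_R$. Since $T=1-A\Gamma$, we get $T\bar s\to s_R$ and $T\mathsf e\to0$ weakly in $L^2(\Omega\times B_R)$. Now \eqref{eq:balance}, \eqref{eq:coercive} and \eqref{eq:error} give
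\begin{equation}\label{eq:HS}
I(R)\lesssim\sqrt{R\,I_{\rm out}(R)}+\kappa R^2 .
\end{equation}
Using instead $|\ip{\bar s,T\mathsf e}|\le2\tn{\Gamma\bar s}\,\tn{\Gamma\mathsf e}$, we get $I(R)\lesssim R+\kappa R^2$.

Let $\tilde I(R)=\int_0^\infty e^{-a}I(R+a)\,da$. The function $\E s_R(x)^2$ increases with $R$, so
\[
I_{\rm out}(R)\le\int_0^\infty e^{-a}\big(I(R+a)-I(R)\big)\,da=\tilde I(R)-I(R)=\tilde I'(R).
\]
For $R\le\kappa^{-1/4}$ we have $\tilde I'\le\tilde I\lesssim R$. Hence \eqref{eq:HS} yields
\[
\tilde I=I+\tilde I'\le C\big(\sqrt{R\tilde I'}+\sqrt\kappa\big).
\]
Either $\tilde I(R_0)\le2C\sqrt\kappa$, or $-(1/\tilde I)'\ge1/(4C^2R)$ on $[R_0,\kappa^{-1/4}]$. In both cases $I(R_0)\le\tilde I(R_0)\lesssim1/\log(1/\kappa)$. Integration by parts under $\mu$ gives
\[
\E[\partial_\psi F_0-F_0\beta_\psi]=-\E[F_0\,s(\psi)]=-\E[F_0\,s_{R_0}(\psi)].
\]
Apply the Cauchy--Schwarz inequality and let $j\to\infty$.
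\end{proof}

\subsection{Proof of the convergence theorem}
\begin{proof}[Proof of Theorem \ref{thm:long}]
\emph{STEP 1: limit points.} By Lemma \ref{lem:moments}, the laws at times $t\ge1$ of all solutions form a tight family. So it suffices for (i) to show that any limit $\nu$ of $\Law(\Phi_i(t_i))$ with $t_i\to\infty$ is Gibbs.

Let $K$ be as in Lemma \ref{lem:speed}, and let $L_i\in[Kt_i,2Kt_i]$ be a power of two. The laws $\rho^i$ at time $t_i$ of the corresponding torus solutions converge to $\nu$. By Lemma \ref{lem:slow}, so do their time averages $\bar\rho^i$ for each fixed $\kappa$.

By Lemma \ref{lem:moments}(i), $\wick{Q(\phi)}_\eps$ converges at a rate $\eps^c$, uniformly under these laws and with uniform moments. The Wick polynomials therefore exist $\nu$-almost surely as limits along $\eps=2^{-k}$, and we can pass to the limit in Lemma \ref{lem:average}. Letting $\kappa\to0$, we find
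\begin{equation}\label{eq:ibp}
\E_\nu[\partial_\psi F_0]=\E_\nu[F_0\beta_\psi]
\end{equation}
for all $\psi\in C_c^\infty(\R^2)$ and all local smooth bounded cylinder functions $F_0$. By Lemma \ref{lem:moments}(ii) and lower semicontinuity of entropy, $\nu\ll\gamma$ on $\F_\Lambda$ for every disc $\Lambda$.

\emph{STEP 2: the Gibbs property.} Let $\psi\in C_c^\infty(\Lambda)$. By \eqref{eq:ibp}, the conditional measures of $\nu$ on the lines $\phi+\R\psi$ have absolutely continuous densities with logarithmic derivative $-\beta_\psi(\phi+\tau\psi)$; see \cite[Section 3.5]{Bog}. By \eqref{eq:binom} this is a polynomial in $\tau$. The densities are therefore proportional to
\[
\exp\big(-\tau\phi(A\psi)-\tfrac12\tau^2\ip{\psi,A\psi}-V_\Lambda(\phi+\tau\psi)\big).
\]
So $e^{V_\Lambda}\nu$ and $\gamma$ transform in the same way under the shift by $\psi$. Hence $\Psi=e^{V_\Lambda}\,d\nu/d\gamma|_{\F_\Lambda}$ is almost surely invariant under all these shifts. It is then measurable with respect to the Gaussian variables orthogonal to every $\phi(A\psi)$, and these generate $\F_{\Lambda^c}$. As $\Psi$ is also $\F_\Lambda$-measurable, the Markov property of $\gamma$ shows that it is $\F_{\partial\Lambda}$-measurable. This proves (i).

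\emph{STEP 3: ergodicity when $\mathsf j(P)=0$.} Let $\Phi,\Phi'$ be solutions, let $L\in[Kt,2Kt]$ be a power of two, and take $\Phi_L,\Phi_L'$ from Lemma \ref{lem:speed}. Let $\Phi^\pm$ be the torus solutions with the same noise as $\Phi_L$, started at time $1$ from $Z_L(1)\pm a$. By the comparison principle in Lemma \ref{lem:speed}, $\Phi^-\le\Phi^+$. If the constant $a$ is large enough, then $\Phi^-\le\Phi_L\le\Phi^+$ with probability at least $1-1/t$. The same construction applies to $\Phi_L'$ with the same $a$, and gives a pair with the same law.

The law of $(\Phi^-,\Phi^+)$ is translation invariant. For $h>0$, the entropy inequality and convexity of $h\mapsto\log\E_{\mu_L}e^{h\phi(1)}$ give
\[
\pm h\,\E[\Phi^\pm(t)(1)]\le\Ent(\Law(\Phi^\pm(t))|\mu_L)\pm hL^2\mathsf M_L(\pm h).
\]
By Lemma \ref{lem:density}, $\E(\Phi^+-\Phi^-)(t,x)\le\mathsf M_L(h)-\mathsf M_L(-h)+o(1)/h$. So this expectation tends to zero as $t\to\infty$. The distance between $\Law(\Phi(t))$ and $\Law(\Phi'(t))$ therefore tends to zero, uniformly in $\Phi$ and $\Phi'$. Taking $\Phi'=\Phi(\tau+\cdot)$ shows that $\Law(\Phi(t))$ is Cauchy. Its limit does not depend on $\Phi$.

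\emph{STEP 4: stationary solutions.} Choose $L_i\to\infty$ and $h_i\downarrow0$ with $\mathsf M_{L_i}(h_i)-\mathsf M_{L_i}(-h_i)\to\mathsf j(P)$. Consider the stationary torus solutions for $P(\phi)\mp h_i\phi$. By Lemma \ref{lem:apriori} and the equation, their remainders are tight in $C((0,\infty);C^1_{\rm loc})$. The Wick powers of $Z_{L_i}$ converge locally to those of $Z$. Along a subsequence we obtain two stationary solutions on $\R^2$ for $P$. By Lemma \ref{lem:moments}, their means differ by $\mathsf j(P)$. This completes (ii), and also shows that solutions exist for every $P$.
\end{proof}

\begin{remark}
For \eqref{eq:quartic}, the only point left undecided is $(r,h)=(r_c,0)$. There the dynamics is ergodic if and only if $m^*(r_c)=0$. We expect this to hold but do not prove it. Theorem \ref{thm:long} gives no rate of convergence.
\end{remark}

\appendix
\section{Estimates of solutions}\label{sec:app}
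Bounds like the following are known for quartic $P$ \cite{MoW,BDW}. For general $P$ we use a doubling argument in the spirit of \cite{PQS}.

\begin{lemma}\label{lem:apriori}
Let $c>0$, and let $v\in C_tC^1$ solve $(\partial_t-\Delta)v=-cv^{n-1}+\sum_{j<n-1}z_jv^j$ on $(-1,0]\times B_2$. Let $\|z\|$ be the largest $L^\infty_t\C^{-\alpha}$ norm of the $z_j$. Then
\[
\sup_{-1/2\le t\le0}\|v(t)\|_{\C^{3/2}(B_1)}\le C(1+\|z\|)^C .
\]
\end{lemma}
\begin{proof}
Suppose first that $|v|\le2$ and $\|z\|\le1$. Then $\|z_jv^j\|_{\C^{-\alpha}}\lesssim1+\|v\|_{\C^{2\alpha}}$. Interior Schauder estimates and interpolation bound $v$ in $L^\infty_t\C^{3/2}$, and in a space-time H\"older norm, on smaller cylinders.

We claim that there are $R$ and $\eps_0$ with the following property: if $|v|\le2$ on $(-R^2,0]\times B_R$ and the local norms of the $z_j$ there are at most $\eps_0$, then $|v(0,0)|<1$. Otherwise compactness gives a bounded solution of $(\partial_t-\Delta)v=-cv^{n-1}$ on $(-\infty,0]\times\R^2$ with $|v(0,0)|\ge1$. Comparison with the ordinary differential equation rules this out.

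Let $a=2/(n-2)>\alpha$. The rescaled function $\eps^av(t_0+\eps^2t,x_0+\eps x)$ solves an equation of the same form, with coefficients of local norm $O(\eps^{a-\alpha}\|z\|)$. Let $M_0=C(1+\|z\|)^C$ with $C$ large. If $|v|=M\ge M_0$ at some point, the claim with $\eps=M^{-1/a}$ gives a point with $|v|>2M$ in the backward cylinder of radius $RM^{-1/a}$. Starting in $[-3/4,0]\times B_{3/2}$ and iterating, we stay in a compact set while $|v|\to\infty$, which is impossible. So $|v|\le M_0$ there. Rescale with $\eps=M_0^{-1/a}$ and apply the first paragraph.
\end{proof}

On $\T_L$, let $\chi_R$ be a smooth cutoff with bounded derivatives, equal to $1$ on $B_R$ and to $0$ outside $B_{R+2}$.

\begin{lemma}\label{lem:moments}
The following bounds hold uniformly over solutions $\Phi=Z+v$, times $t\ge1$, points $x$, and $R\ge1$.
\begin{enumerate}[(i)]
\item On $\R^2$ and $\T_L$, all moments of $|v(t)|_{3/2,x}$, of $|\wick{Q(\Phi(t))}|_{-\alpha,x}$ and of $\eps^{-c}|\wick{Q(\Phi(t))}-\wick{Q(\Phi(t))}_\eps|_{-\alpha,x}$ are bounded, for each polynomial $Q$ and some $c>0$.
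\item On $\T_L$, $\Ent(\Law(Z(t)+\chi_Rv(t))\,|\,\gamma_L)\lesssim R^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from Lemma \ref{lem:apriori} and \eqref{eq:binom}, and it holds throughout $[t-\frac12,t]$. For (ii) we use the time shift of \cite{MS}, as in \cite{BDW}. Multiply $\chi_Rv$ by a smooth function of time which vanishes at $t-\frac12$ and equals $1$ at $t$. The equation for this product gives
\[
\chi_Rv(t)=\int_{t-1/2}^te^{-(t-\tau)A}b(\tau)\,d\tau=\int_{t-1/4}^te^{-(t-\tau)A}\tilde b(\tau)\,d\tau,
\]
where $b$ is adapted, $\E\|b(\tau)\|_{\H^{-1/2}}^2\lesssim R^2$, and $\tilde b(\tau)=2e^{-(t-\tau)A}b(2\tau-t)$. The process $\tilde b$ is adapted, and $\E\|\tilde b(\tau)\|_{L^2}^2\lesssim(t-\tau)^{-1/2}R^2$. Girsanov's theorem bounds the entropy by $\frac14\E\int\|\tilde b\|_{L^2}^2d\tau$.
\end{proof}

A propagation estimate for quartic $P$ is proved in \cite{BDW}. For Lemma \ref{lem:slow} we need the speed to be linear.

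\begin{lemma}\label{lem:speed}
There is $K\ge1$ with the following property. For a solution $\Phi$ on $\R^2$ and $L\ge Kt$, there is a solution $\Phi_L$ on $\T_L$, started at time $1$ from $Z_L(1)$ plus a $C^1$ function, such that for each $R$
\[
\P\Big(\sup_{B_R}|\Phi(t)-\Phi_L(t)|>e^{-t}\Big)\to0\qquad(t\to\infty),
\]
uniformly in $\Phi$ and $L$. Moreover, torus solutions with the same noise which are ordered at time $1$ stay ordered.
\end{lemma}
\begin{proof}
Drive the torus equation by the restriction of $\xi$ to $[-L/2,L/2)^2$. Then $Z-Z_L$ is smooth inside this square. Start from $Z_L(1)+\chi_{L/4}(\Phi(1)-Z_L(1))$. On $B_{L/4}$ let $D=\Phi-\Phi_L$ after time $1$, and $D=0$ before. Then
\[
(\partial_t+A)D=-aD,\qquad a=\int_0^1\wick{P''(\Phi-\tau D)}\,d\tau .
\]
Let $u$ be the convolution of $-a$ with the heat kernel, smoothly truncated at parabolic distance $\frac12$. Then $(\partial_t-\Delta)u=-a+b$, where $b$ is the convolution of $a$ with a test function. The function $\hat D=e^{-u}D$ solves
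\begin{equation}\label{eq:hat}
(\partial_t-\Delta)\hat D=2\nabla u\cdot\nabla\hat D+(|\nabla u|^2-b-1)\hat D .
\end{equation}
This equation has locally bounded coefficients. The same transformation on the torus gives the comparison principle.

For a unit cube $\square$ of the space-time lattice, let $Z_\square$ solve the linear equation driven by the noise in the concentric cube of side $40$. The difference $Z-Z_\square$ is smooth near $\square$. So Lemma \ref{lem:apriori} applies to $\Phi-Z_\square$ and to $\Phi-D-Z_\square$. After time $1$ and on $B_{L/5}$, it gives
\[
1+|D|+|u|+|\nabla u|^2+|b|\le X_\square\quad\text{on }\square,
\]
where $X_\square$ is a fixed polynomial in local norms of the Wick powers of $Z_\square$. The family $(X_\square)$ is stationary and finitely dependent, and has all moments.

By \cite{CGGK}, for i.i.d.\ weights on $\Z^3$ with all moments, almost surely every sufficiently large connected set $\mathcal A\ni0$ has weight at most $C|\mathcal A|$. Split $(X_\square)$ into finitely many i.i.d.\ families. With probability tending to one as $t\to\infty$, we then have $\sum_{\square\in\mathcal A}X_\square\le C|\mathcal A|$ for all connected $\mathcal A$ which cover $(t,0)$ and have at least $t-1$ cubes.

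Let $x\in B_R$. Run a Brownian motion with generator $\Delta$ backward from $(t,x)$, until it reaches time $1$ or leaves $B_{L/5}$. Let $\mathcal A$ consist of the cubes within distance $2$ of the unstopped path over $[1,t]$ or of $\{t\}\times B_R$. The path spends at most unit time in each cube. The Feynman--Kac and Girsanov formulas for \eqref{eq:hat}, followed by the Cauchy--Schwarz inequality, give on the above event
\[
D(t,x)^2\le\mathbf E\Big[1_{\{\text{exit}\}}\exp\Big(C\sum_{\square\in\mathcal A}X_\square\Big)\Big]\le\mathbf P(\text{exit})^{1/2}\,\big(\mathbf Ee^{C'|\mathcal A|}\big)^{1/2}.
\]
The number of unit displacements of a Brownian motion in unit time has all exponential moments. Hence $\mathbf Ee^{C'|\mathcal A|}\le C_Re^{C''t}$. For large $t$, $\mathbf P(\text{exit})\le4e^{-cL^2/t}\le4e^{-cK^2t}$. Choose $K$ large.
\end{proof}

\end{document}
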